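\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fH}{\mathfrak{H}}
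\newcommand{\G}{\Gamma}
\newcommand{\GR}{\Gamma_{\R}}
\newcommand{\DR}{\Delta_{\R}}
\newcommand{\bs}{\backslash}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Non-algebraic torsion classes on ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that torsion cohomology classes on compact quotients of the complex ball need not be algebraic. Non-algebraic classes of order two occur, in codimension two and in most other codimensions, in every commensurability class of compact arithmetic ball quotients of simplest type and dimension at least seven. Classes of any prime order occur once the dimension is large. More generally, we prove a Godeaux--Serre theorem for ball quotients: the mod $p$ cohomology of any finite group injects, in any given range of degrees, into that of a ball quotient. The main step is to extend the strict hyperbolization map of a flat cube complex from a real hyperbolic manifold to a complex hyperbolic manifold. The extension is built from periods of theta series.
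\end{abstract}

\maketitle

\section{Introduction}

Quotients of the complex ball belong both to negative curvature and to algebraic geometry. By a \emph{ball quotient} we mean a manifold $X=\Lambda\bs\B^n$, where $n\geq 2$ and $\Lambda<\PU(n,1)$ is a torsion-free cocompact lattice. It is a closed negatively curved manifold and also a rigid smooth projective variety. One may therefore ask which of its cohomology classes are \emph{algebraic}, that is, integral combinations of classes of subvarieties.

The best understood examples are the arithmetic ball quotients \emph{of simplest type}, which are defined by Hermitian forms over CM fields (see Section \ref{subsec:lattices}). For those given by congruence subgroups, Bergeron, Millson and Moeglin \cite{BMM} proved the rational Hodge conjecture in codimensions $c\leq n/3$ and $c\geq 2n/3$. Their methods are automorphic and do not see torsion.

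Every torsion class of even degree is an integral Hodge class, so the integral Hodge conjecture predicts that it is algebraic. Atiyah and Hirzebruch \cite{AH} showed that this prediction fails for general projective varieties. Their examples come from the Godeaux--Serre construction \cite{Serre}, which produces varieties with finite fundamental group $G$ that capture the low degree cohomology of $G$. These varieties are very far from ball quotients. To our knowledge, it was not known whether torsion classes on ball quotients are always algebraic. We show that they are not.

Throughout the introduction, $\cC$ denotes an arbitrary commensurability class of $n$-dimensional arithmetic ball quotients of simplest type.

\begin{theoremalpha}\label{thm:torsion}\hfill
\begin{enumerate}
\item If $n\geq 7$, then $\cC$ contains a ball quotient $X$ such that $H^{2c}(X;\Z)$ has a non-algebraic class of order $2$ for every $c$ with
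\[
2\leq c\leq n-3\qquad\text{and}\qquad \Big|c-\frac{n-1}{2}\Big|\geq 1.
\]
\item For every prime $p$ and every $c\geq 2$ there is $n_0$ such that, if $n\geq n_0$, then $\cC$ contains a ball quotient $X$ with a non-algebraic class of order $p$ in $H^{2c}(X;\Z)$.
\end{enumerate}
\end{theoremalpha}

Part (2) is a consequence of the following version of the Godeaux--Serre construction.

\begin{theoremalpha}\label{thm:GS}
For every finite group $G$ and every $k\geq 0$ there is $n_0$ with the following property. If $n\geq n_0$, then $\cC$ contains a ball quotient $X$ with a surjection $\pi_1(X)\to G$ such that
\[
H^j(G;\F_p)\longrightarrow H^j(X;\F_p)
\]
is injective for all primes $p$ and all $j\leq k$.
\end{theoremalpha}

\subsection{From flat manifolds to ball quotients}
All the classes above are pulled back from flat manifolds. Let $B_n$ be the group of signed permutation matrices of size $n$. Then $\cE_n=\Z^n\rtimes B_n$ is the automorphism group of the standard cubulation of $\R^n$. A compact \emph{flat cube complex} is a manifold $F=\Pi\bs\R^n$, where $\Pi<\cE_n$ is torsion-free and of finite index.

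Strict hyperbolization turns such a complex into a closed real hyperbolic manifold $Y$ with a degree one map $Y\to F$ \cite{CD,Belegradek,BRR}. Our main geometric result is that this map can be made to factor through a ball quotient.

\begin{theoremalpha}\label{thm:transfer}
Let $F$ be a compact flat cube complex of dimension $n\geq 2$. Then there are a ball quotient $X$ in $\cC$, a closed real hyperbolic $n$-manifold $Y$, a totally geodesic immersion $Y\to X$, and a continuous map $X\to F$, such that the composition $Y\to F$ respects orientation characters and has degree $\pm1$.

In particular, $\pi_1(X)\to\pi_1(F)$ is surjective, and $H^*(F;A)\to H^*(X;A)$ is split injective for every abelian group $A$.
\end{theoremalpha}

By increasing the dimension, one can remove the assumption that $F$ is cubical.

\begin{corollary}\label{cor:flat}
For every closed flat manifold $F$ there is $n_0$ such that, if $n\geq n_0$, then $\cC$ contains a ball quotient $X$ with a $\pi_1$-surjective map $X\to F$ that is split injective on cohomology with any constant coefficients.
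\end{corollary}

Theorem \ref{thm:transfer} also carries other topological obstructions over to ball quotients. Recall from \cite{BO2} that a class has \emph{coniveau} at least $1$ if it vanishes outside a divisor. It has \emph{strong coniveau} at least $1$ if it is a sum of Gysin images from smooth projective varieties of smaller dimension.

\begin{corollary}\label{cor:coniveau}
If $n\geq 6$, then $\cC$ contains a ball quotient $X$ with a class in $H^3(X;\Z)$ that has coniveau at least $1$ but strong coniveau $0$.
\end{corollary}

Our lattices are arithmetic, but we do not claim that they are congruence subgroups. Theorem \ref{thm:torsion} also says nothing in dimensions $3$ to $6$. Thus the following remains open here.

\begin{question}
Is there a non-algebraic torsion class on a congruence ball quotient, or on a ball quotient of dimension at most $6$?
\end{question}

\subsection{Extending the classes of walls}
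The class $\cC$ is represented by a principal congruence subgroup $\G$ whose real matrices form a cocompact lattice $\GR$ in $\SO_0(n,1)$. The map $Y\to F$ is built from homomorphisms $\GR\to\Z$ that count signed crossings with certain families of hyperplanes in $\Hy^n$. We call these \emph{wall homomorphisms} (Definition \ref{def:wall}).

To prove Theorem \ref{thm:transfer} we must extend them to a finite index subgroup of $\G$. Inside a real hyperbolic lattice of simplest type one would use a virtual retraction \cite{BHW}. That is impossible here, since for $n\geq 3$ a K\"ahler group cannot retract onto a cocompact lattice in $\SO_0(n,1)$ \cite{CT}. Our main technical result is a substitute.

\begin{theoremalpha}\label{thm:extension}
Let $t\colon\GR\to\Q$ be a wall homomorphism. Then there are a finite index subgroup $\G'<\G$ and a homomorphism $\G'\to\Q$ that agrees with $t$ on $\G'\cap\GR$.
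\end{theoremalpha}

The proof runs as follows. The homomorphism $t$ is a Fourier coefficient of the periods of a family of closed $1$-forms $\omega_\tau$ on $\Hy^n$. When the parameter $\tau$ lies in the CM field of $\G$, the holomorphic continuation of $\omega_\tau$ to the ball is invariant under a finite index subgroup of $\G$. Such parameters are dense, and this forces every Fourier coefficient to extend.

\subsection{Related work}
After \cite{AH}, non-algebraic torsion classes were found in dimension $5$ by Soul\'e and Voisin \cite{SV}, and in dimension $3$ by Benoist and Ottem \cite{BO1}. Both constructions specialize a very general member of a family, whereas ball quotients do not deform. Among aspherical varieties, Engel, de Gaay Fortman and Schreieder \cite{EGS} disproved the integral Hodge conjecture for very general principally polarized abelian varieties of dimension at least $4$. The cohomology of these is torsion-free. The obstruction that we use is the original one of \cite{AH}.

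The real hyperbolic part of our argument is not new. The equivariant map to a torus in Proposition \ref{prop:CDmap} is that of Charney and Davis \cite[Section 6]{CD}. Belegradek \cite[Lemma 3.2]{Belegradek} observed that hyperbolized flat cube complexes are hyperbolic manifolds. Bustamante, Reyes and Riolo \cite{BRR} showed that they are commensurable with the manifold used to hyperbolize. They used this to move characteristic classes of flat manifolds, notably those of Lee and Szczarba \cite{LS}, into prescribed real hyperbolic commensurability classes. Section \ref{sec:real} gives a self-contained version of this technique with explicit walls.

On $\Hy^n$, the forms $\omega_\tau$ are the degree one theta series of Kudla and Millson \cite{KM}. The error function computation of their periods is of the kind used by Zwegers \cite{Zwegers}. Holomorphic $1$-forms on ball quotients were constructed from theta series by Kazhdan \cite{Kazhdan} and Shimura \cite{Shimura}, and the comparison of the two constructions is an explicit instance of a seesaw in the sense of Kudla \cite{Kudla}. Raghunathan and Venkataramana \cite{RV} showed that such forms can have non-zero restriction to real hyperbolic submanifolds. Theorem \ref{thm:extension} goes in the opposite direction, since it extends a prescribed class.

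\subsection*{Organization of the paper}
Section \ref{sec:real} sets up the lattices and their walls and hyperbolizes flat cube complexes. In Section \ref{sec:complex} we deduce Theorem \ref{thm:transfer} from Theorem \ref{thm:extension}. Section \ref{sec:flat} constructs the flat manifolds that we need as input. Section \ref{sec:applications} contains the proofs of Theorems \ref{thm:torsion} and \ref{thm:GS} and of the two corollaries. Theorem \ref{thm:extension} is proved in Section \ref{sec:theta}.

\section{Walls and flat cube complexes}\label{sec:real}

In this section we fix notation and construct the real hyperbolic manifold $Y$ of Theorem \ref{thm:transfer}.

\subsection{Lattices of simplest type}\label{subsec:lattices}
Let $K\subset\R$ be a totally real number field of degree $d\geq 2$, and let $E\subset\C$ be a totally imaginary quadratic extension of $K$. Choose embeddings $x\mapsto x^{(k)}$ of $E$ in $\C$, for $1\leq k\leq d$, that extend the real embeddings of $K$. We take the first one to be the inclusion.

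Let $h$ be a Hermitian form on $E^{n+1}$ that has signature $(n,1)$ at the first embedding and is positive definite at the others. Its integral isometries form a cocompact lattice in $\PU(n,1)$. The lattices commensurable with one of these are the cocompact arithmetic lattices \emph{of simplest type}.

By Landherr's theorem \cite{Landherr}, $h$ is determined by its rank, discriminant and signatures. We may therefore assume that its matrix in the standard basis $e_0,\dots,e_n$ is
\[
S=\diag(-a,1,\dots,1),\qquad a\in\cO_K,\quad a>0,\quad a^{(k)}<0\ \text{ for }k\geq 2.
\]
We write $(x,y)=x^\T Sy$ for the associated \emph{bilinear} form and $q(x)=(x,x)$, so that $h(x,y)=(x,\bar y)$. The ball $\B^n$ is the set of $h$-negative lines in $\C^{n+1}$. We regard
\[
\Hy^n=\{z\in\R^{n+1}: q(z)=-1,\ z_0>0\}
\]
as a totally geodesic subspace of $\B^n$, with base point $o=e_0/\sqrt a$. For $z\in\Hy^n$, the quadratic form $x\mapsto q(x)+2(x,z)^2$ on $\R^{n+1}$ is positive definite.

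For an integer $m\geq 3$, set
\[
\G=\{g\in\SL_{n+1}(\cO_E): g^\T S\bar g=S,\ g\equiv 1 \bmod m\},\qquad \GR=\G\cap\SL_{n+1}(\cO_K).
\]
These groups are finitely generated, and they are torsion-free by Minkowski's lemma. The next fact goes back to Millson and Raghunathan \cite{MR}.

\begin{lemma}\label{lem:sheet}
The level $m$ can be chosen so that $\GR<\SO_0(n,1)$.
\end{lemma}

\begin{proof}
The group $\SO(q;\cO_K)$ is finitely generated, so its spinor norms form a finite subgroup of $K^\times/K^{\times2}$. For each non-trivial element of this subgroup, choose an odd prime $\mathfrak p$ of $K$ at which it is not a square. Let $m$ be divisible by all these primes.

The level $\mathfrak p$ congruence subgroup of $\SO(q;\cO_{K,\mathfrak p})$ is a pro-$p$ group with $p$ odd, so each of its elements is a square. Hence the spinor norm of every $\gamma\in\GR$ is a square at each of the chosen primes, and is therefore trivial. Finally, $\SO_0(n,1)$ is the kernel of the real spinor norm.
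\end{proof}

We fix such an $m$. Then $\GR$ acts on $\Hy^n$ freely and cocompactly, preserving the orientation. Let $B_n$ act by signed permutations of $e_1,\dots,e_n$, fixing $e_0$. It normalizes $\G$ and $\GR$ and meets them trivially, so we obtain discrete groups
\[
\Delta=\G\rtimes B_n,\qquad \DR=\GR\rtimes B_n .
\]
We write $b\colon\Delta\to B_n$ for the projection.

\subsection{Walls}
Given $u\in\cO_K^{n+1}$ and a totally positive $s\in\cO_K$, consider the $\GR$-invariant set
\[
\cV(u,s)=\{v\in u+m\cO_K^{n+1}: q(v)=s\}.
\]
The hyperplanes $v^\perp\cap\Hy^n$, for $v\in\cV(u,s)$, are its \emph{walls}. Suppose that $z$ stays in a compact subset of $\Hy^n$ and that $|(v,z)|$ is bounded. Then all conjugates of $v$ are bounded, so there are finitely many such $v$. In particular, the walls are locally finite.

\begin{definition}\label{def:wall}
The \emph{wall homomorphism} of $\cV(u,s)$ is
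\[
t_{u,s}\colon\GR\to\Q,\qquad t_{u,s}(\gamma)=\frac12\sum_{v\in\cV(u,s)}\big(\sgn(v,\gamma o)-\sgn(v,o)\big),
\]
where $\sgn 0=0$.
\end{definition}

Only walls that meet the segment $[o,\gamma o]$ contribute, so the sum is finite. Reindexing by $v\mapsto\gamma v$ shows that $t_{u,s}(\gamma\delta)=t_{u,s}(\gamma)+t_{u,s}(\delta)$. We will use the sets $\cV_i=\cV(e_i,1)$ and the homomorphisms $t_i=t_{e_i,1}$, for $1\leq i\leq n$.

\begin{lemma}\label{lem:walls}\hfill
\begin{enumerate}
\item Let $v\in\cV_i$ and $w\in\cV_j$. If $|(v,z)|\leq\frac12$ and $|(w,z)|\leq\frac12$ for some $z\in\Hy^n$, then $(v,w)=\delta_{ij}$. If moreover $i=j$, then $v=w$.
\item A point of $\Hy^n$ lies on a wall of $\cV_i$ for every $i$ if and only if it belongs to $\GR\, o$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Projecting $v$ and $w$ to $z^\perp$ and applying the Cauchy--Schwarz inequality gives $|(v,w)|\leq\frac54+\frac14$. At the other embeddings $q$ is positive definite, so $|(v,w)^{(k)}|\leq1$. Thus all conjugates of $(v,w)-\delta_{ij}$ have absolute value less than $3$. This number lies in $m\cO_K$, so it is zero. If $i=j$, then $q(v-w)=0$, and $v=w$ because $q$ is anisotropic.

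(2) The point $o$ lies on the walls $e_i^\perp$, which gives one direction. Conversely, suppose that $(v_i,z)=0$ with $v_i\in\cV_i$ for each $i$. By (1), the vectors $v_1,\dots,v_n$ are orthonormal. Define $v_0$ by
\[
(v_0,x)=-a\det(x,v_1,\dots,v_n)\qquad\text{for all }x.
\]
Each coordinate of $v_0$ is a cofactor or $-a$ times a cofactor. Hence $v_0$ is integral and $v_0\equiv e_0 \bmod m$. It is also orthogonal to $v_1,\dots,v_n$.

Let $g$ be the matrix with columns $v_0,\dots,v_n$. Then $g\equiv1\bmod m$ and $q(v_0)=-a\det g$. Computing the Gram determinant gives $q(v_0)=-a(\det g)^2$. Therefore $\det g=1$ and $g\in\GR$. The point $g^{-1}z\in\Hy^n$ is orthogonal to $e_1,\dots,e_n$, so it equals $o$.
\end{proof}

\subsection{The hyperbolization map}

\begin{proposition}\label{prop:CDmap}
Let $t=(t_1,\dots,t_n)$. The formula $\rho_\R(\gamma\beta)=(t(\gamma),\beta)$, for $\gamma\in\GR$ and $\beta\in B_n$, defines a homomorphism $\rho_\R\colon\DR\to\cE_n$. For every torsion-free finite index subgroup $\Pi<\cE_n$, the quotient $Y=\rho_\R^{-1}(\Pi)\bs\Hy^n$ is a closed manifold, and $\rho_\R$ is induced by a map $Y\to\Pi\bs\R^n$ that respects orientation characters and has degree $\pm1$.
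\end{proposition}

\begin{proof}
Choose a smooth odd function $\chi\colon\R\to\R$ that equals $\frac12$ on $[\frac12,\infty)$ and has positive derivative on $(-\frac12,\frac12)$. Define $f\colon\Hy^n\to\R^n$ by the locally finite sums
\[
f_i(z)=\sum_{v\in\cV_i}\big(\chi((v,z))-\chi((v,o))\big).
\]
By Lemma \ref{lem:walls}(1), at most one $v\in\cV_i$ satisfies $|(v,z)|\leq\frac12$, and for $z=o$ this vector is $e_i$. If there is such a $v$, then $f_i(z)\equiv\chi((v,z))\bmod\Z$. Otherwise $f_i(z)\equiv\frac12\bmod\Z$. So Lemma \ref{lem:walls}(2) gives
\[
f^{-1}(\Z^n)=\GR\, o.
\]
Near $o$ we have $f(z)=(\chi(z_1),\dots,\chi(z_n))$, so $f$ is a local diffeomorphism at $o$.

If $z\in\GR\,o$ and $v\in\cV_i$, then $\chi((v,z))=\frac12\sgn(v,z)$. Hence $f(\gamma o)=t(\gamma)$ for $\gamma\in\GR$, and this vector lies in $\Z^n$. Reindexing the sums gives $f(\gamma z)=f(z)+t(\gamma)$. If $\beta\in B_n$ and $\beta e_i=\pm e_j$, then $\beta\cV_i=\pm\cV_j$. Since $\chi$ is odd, it follows that $f(\beta z)=\beta f(z)$. Thus $\rho_\R$ is a homomorphism and $f$ is $\rho_\R$-equivariant.

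The kernel of $\rho_\R$ lies in $\GR$, so $\rho_\R^{-1}(\Pi)$ is torsion-free, and $f$ descends to a map $Y\to\Pi\bs\R^n$ of closed manifolds. An element $\delta\in\DR$ reverses the orientation of $\Hy^n$ exactly when $\det b(\delta)=-1$, so this map respects orientation characters. The fibre over the image of $0$ is
\[
\ker\rho_\R\bs f^{-1}(0)=\ker t\,\bs\{\gamma o: t(\gamma)=0\}.
\]
This is a single regular point, so the degree is $\pm1$.
\end{proof}

\section{Ball quotients over flat cube complexes}\label{sec:complex}

In this section we assume Theorem \ref{thm:extension} and prove Theorem \ref{thm:transfer}. The first step is to make the extension compatible with $B_n$.

\begin{proposition}\label{prop:rho}
There are a finite index subgroup $\Lambda<\Delta$ containing $\DR$ and a homomorphism $\rho\colon\Lambda\to\cE_n$ that extends $\rho_\R$ and has torsion-free kernel.
\end{proposition}

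\begin{proof}
Apply Theorem \ref{thm:extension} to $t_1,\dots,t_n$ and pass to a normal core. We obtain a finite index normal subgroup $N\lhd\Delta$ contained in $\G$, and a homomorphism $\psi\colon N\to\Q^n$ that agrees with $t$ on $N\cap\GR=N\cap\DR$.

For $\delta\in\DR$, consider the homomorphism
\[
\psi^\delta\colon N\to\Q^n,\qquad \psi^\delta(x)=b(\delta)^{-1}\psi(\delta x\delta^{-1}).
\]
It depends only on the class of $\delta$ in the finite group $\DR/(N\cap\DR)$. It agrees with $t$ on $N\cap\GR$, because $\rho_\R$ is a homomorphism. After replacing $\psi$ by the average of the $\psi^\delta$, we may assume that
\begin{equation}\label{eq:equivariance}
\psi(\delta x\delta^{-1})=b(\delta)\psi(x)\qquad\text{for all }x\in N,\ \delta\in\DR .
\end{equation}

Since $N$ is finitely generated, $N_0=\psi^{-1}(\Z^n)$ has finite index in $N$. By \eqref{eq:equivariance}, it is normalized by $\DR$. Set
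\[
\Lambda=N_0\DR,\qquad \rho(x\delta)=(\psi(x),1)\cdot\rho_\R(\delta)\quad\text{for }x\in N_0,\ \delta\in\DR .
\]
The map $\rho$ is well defined because $\psi=t$ on $N_0\cap\DR$, and it is a homomorphism by \eqref{eq:equivariance}. Its linear part is $b$, so its kernel lies in the torsion-free group $\G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Write $F=\Pi\bs\R^n$ and choose $\G$ in the given commensurability class. The group $\rho^{-1}(\Pi)$ has finite index in $\Delta$. It is torsion-free, because $\Pi$ and $\ker\rho$ are. Hence $X=\rho^{-1}(\Pi)\bs\B^n$ is a ball quotient in $\cC$.

Let $Y$ be as in Proposition \ref{prop:CDmap}. The inclusion $\Hy^n\subset\B^n$ induces a totally geodesic immersion $Y\to X$. Since $F$ is aspherical, $\rho$ is induced by a map $X\to F$. The composition $Y\to X\to F$ induces $\rho_\R$, so it is homotopic to the map of Proposition \ref{prop:CDmap}.

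A map of degree $\pm1$ that respects orientation characters is $\pi_1$-surjective. By Poincar\'e duality with twisted coefficients, it is also split injective on cohomology. Both properties pass from $Y\to F$ to $X\to F$.
\end{proof}

\section{Flat manifolds with prescribed cohomology}\label{sec:flat}

In this section we construct the flat manifolds to which Theorem \ref{thm:transfer} will be applied. A \emph{Bieberbach group} is a finitely generated, torsion-free, virtually abelian group. These are exactly the fundamental groups of closed flat manifolds.

\subsection{Cubulating flat manifolds}

\begin{lemma}\label{lem:cubical}
Let $\Pi$ be a Bieberbach group. For all large $n$, it is a retract of a torsion-free finite index subgroup of $\cE_n$.
\end{lemma}

\begin{proof}
Let $T\lhd\Pi$ be the translation lattice and $\Phi=\Pi/T$. Since $H^2(\Phi;T\otimes\Q)=0$, the group $\Pi$ embeds in $(T\otimes\Q)\rtimes\Phi$. For all large $n$, the module $T\otimes\Q$ is a summand of a faithful permutation module $\Q^n$, which can be taken to be a sum of regular and trivial modules.

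Choose a $\Phi$-invariant lattice $T'$ in an invariant complement. Then $T'\rtimes\Pi$ is a torsion-free, finitely generated subgroup of $\Q^n\rtimes B_n$ that contains a lattice of translations and retracts onto $\Pi$. Conjugating by a homothety clears denominators and moves it into $\cE_n$.
\end{proof}

\subsection{Approximating finite groups}
Fix a finite group $G$. We use Higman's theorem \cite{Higman} that $L/[R,R]$ is torsion-free whenever $R$ is a normal subgroup of a free group $L$. Applied to a presentation of $G$ with finitely many generators, it shows that some Bieberbach group surjects onto $G$.

\begin{lemma}\label{lem:double}
Let $\phi\colon\Pi\to G$ be a surjection from a Bieberbach group. Then there are a Bieberbach group $\Pi'$ and homomorphisms $\phi'\colon\Pi'\to G$ and $i_1,i_2\colon\Pi\to\Pi'$ such that $\phi'i_1=\phi$, the map $\phi'i_2$ is trivial, and $i_1=i_2$ on $\ker\phi$.
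\end{lemma}

\begin{proof}
Let $j_1,j_2\colon G\to G*G$ be the two inclusions. Let $\nabla\colon G*G\to G$ be the identity on both factors, and let $\pi\colon G*G\to G$ be the identity on the first factor and trivial on the second. The subgroup $R=\ker\nabla\cap\ker\pi$ is normal and of finite index. So $D=(G*G)/[R,R]$ is finitely generated and virtually abelian, and $\nabla$ and $\pi$ descend to $D$. Define
\[
\Pi'=\{(\gamma,\delta)\in\Pi\times D:\phi(\gamma)=\nabla(\delta)\},\qquad
\phi'(\gamma,\delta)=\pi(\delta),\qquad
i_s(\gamma)=(\gamma,j_s\phi(\gamma)).
\]
The three required identities follow from these formulas.

The group $\Pi'$ has finite index in $\Pi\times D$, and it is an extension of $\Pi$ by $\ker\nabla/[R,R]$. By the Kurosh theorem, $\ker\nabla$ is free, so $\ker\nabla/[R,R]$ is torsion-free. Hence $\Pi'$ is a Bieberbach group.
\end{proof}

\begin{proposition}\label{prop:approx}
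For every $k\geq0$ there are a Bieberbach group $\Pi$ and a surjection $\Pi\to G$ such that $H^j(G;\F_p)\to H^j(\Pi;\F_p)$ is injective for all primes $p$ and all $j\leq k$.
\end{proposition}

\begin{proof}
Start with any surjection $\phi_0\colon\Pi_0\to G$ from a Bieberbach group. Apply Lemma \ref{lem:double} repeatedly to obtain surjections $\phi_k\colon\Pi_k\to G$, and set $N_k=\ker\phi_k$. We show that $\Pi_k$ has the required property.

Fix $p$, and take all homology with coefficients in $\F_p$. Let $W^k$ be the complex of $N_k$-coinvariants of the bar resolution of $\F_p$ over $\F_p\Pi_k$. It is a complex of $\F_pG$-modules that computes $H_*(N_k)$, and its complex of $G$-coinvariants $(W^k)_G$ computes $H_*(\Pi_k)$. Let $P$ be the minimal projective resolution of $\F_p$ over $\F_pG$. By minimality, the differential of $P_G$ is zero.

We claim that there is an augmentation-preserving $G$-chain map $\sigma\colon P_{\leq k}\to W^k$. For $k=0$ this holds because $P_0$ is projective. Suppose that $\sigma$ is given for some $k$, and let $x\in P_{k+1}$. The cycle $\sigma(\partial x)$ maps to zero in $(W^k)_G$, since $\partial x$ maps to zero in $P_G$. Thus its class lies in the kernel of $H_k(N_k)\to H_k(\Pi_k)$.

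The homomorphism $i_1$ induces a $G$-chain map $W^k\to W^{k+1}$. The restriction $i_1\colon N_k\to N_{k+1}$ extends to $i_2\colon\Pi_k\to N_{k+1}$, so its effect on homology factors through $H_k(\Pi_k)$. Therefore $i_1\sigma(\partial x)$ is a boundary. As $P_{k+1}$ is projective, $i_1\sigma$ extends to $P_{\leq k+1}$. This proves the claim.

Now compose $\sigma$ with the map from $W^k$ to the bar resolution of $G$. The result extends to a chain homotopy equivalence between resolutions of $\F_p$. Hence, for $j\leq k$, the composition
\[
H_j(G)=(P_j)_G\longrightarrow H_j(\Pi_k)\longrightarrow H_j(G)
\]
is an isomorphism. The second map is thus surjective, and its dual is injective.
\end{proof}

\subsection{Small examples at the prime two}\label{subsec:Bott}
For $k\geq1$ and $1\leq j\leq k$, let $s_j\in\cE_k$ add $1$ to the $j$-th coordinate and, if $j<k$, change the sign of the next coordinate. The quotient $F_k=\langle s_1,\dots,s_k\rangle\bs\R^k$ is a flat cube complex. Up to reordering and rescaling the coordinates, it is the manifold of Lee and Szczarba \cite{LS}.

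The manifold $F_k$ is a real Bott manifold, that is, an iterated $\R P^1$-bundle. Its cohomology ring is
\[
H^*(F_k;\F_2)=\F_2[x_1,\dots,x_k]\big/\big(x_1^2,\ x_j^2+x_{j-1}x_j\ \ (2\leq j\leq k)\big),
\]
where the generators have degree one and $x_1\cdots x_k\neq0$; see \cite[Section 2]{KamMas}. The relations give $x_j^r=x_jx_{j-1}^{r-1}$ for $j\geq 2$ and $r\geq1$. Therefore
\begin{equation}\label{eq:height}
x_k^k=x_1\cdots x_k\neq0\qquad\text{and}\qquad x_k^{k+1}=0.
\end{equation}

\section{Applications}\label{sec:applications}

In this section we prove Theorems \ref{thm:torsion} and \ref{thm:GS} and Corollaries \ref{cor:flat} and \ref{cor:coniveau}.

\subsection{Flat manifolds and finite groups}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
By Lemma \ref{lem:cubical}, for all large $n$ the manifold $F$ is a homotopy retract of an $n$-dimensional flat cube complex $F'$. Apply Theorem \ref{thm:transfer} to $F'$ and compose with the retraction $F'\to F$.
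\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GS}]
Apply Corollary \ref{cor:flat} to a flat manifold whose fundamental group is given by Proposition \ref{prop:approx}.
\end{proof}

\subsection{Non-algebraic classes}
Let $\beta\colon H^j(X;\F_p)\to H^{j+1}(X;\Z)$ be the Bockstein homomorphism, and let $Q_0$ be its reduction mod $p$. Let $Q_1$ be the next Milnor operation, which has degree $2p-1$. For $p=2$ we have $Q_0=\Sq^1$ and $Q_1=\Sq^3+\Sq^2\Sq^1$. The operations $Q_0$ and $Q_1$ are anticommuting derivations. On a class $x$ of degree one, $Q_1x=(Q_0x)^p$ up to sign.

If $X$ is smooth and projective, then $Q_1$ vanishes on the mod $p$ reduction of every algebraic class \cite{AH}; see also \cite{Totaro}. This gives the following criterion.

\begin{lemma}[Atiyah--Hirzebruch]\label{lem:AH}
Let $X$ be a smooth projective variety and $\theta\in H^{2c-1}(X;\F_p)$. If $Q_1Q_0\theta\neq0$, then $\beta\theta\in H^{2c}(X;\Z)$ is a non-algebraic class of order $p$.
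\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
For (1), apply Theorem \ref{thm:transfer} to $F=F_1\times F_2\times F_{n-3}$. Let $u,y,x\in H^1(X;\F_2)$ be the pullbacks of the last generators of the three factors. By \eqref{eq:height}, the K\"unneth formula and injectivity, we have
\[
u^2=0,\qquad y^3=0,\qquad uy^2x^j\neq0\quad\text{for }j\leq n-3.
\]
Suppose first that $2\leq c\leq(n-3)/2$, and set $\theta=uyx^{2c-3}$. Then
\[
Q_0\theta=uy^2x^{2c-3}+uyx^{2c-2},\qquad Q_1Q_0\theta=uy^2x^{2c}\neq0.
\]
So Lemma \ref{lem:AH} applies in codimension $c$.

The remaining codimensions follow by duality. The operations $Q_0$ and $Q_1$ vanish when their target is $H^{2n}(X;\F_2)$. Indeed, $\Sq^1$ vanishes there because $X$ is orientable, and hence so does $\Sq^3=\Sq^1\Sq^2$. Moreover, for $\eta$ of degree $2n-3$, Wu's formula gives
\[
\Sq^2\Sq^1\eta=w_2\Sq^1\eta=\Sq^1(w_2\eta)=0,
\]
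since $w_2$ is the reduction of an integral class.

With $\theta$ as above, choose $\eta\in H^{2n-2c-3}(X;\F_2)$ such that $(Q_1Q_0\theta)\,\eta\neq0$. As the two operations are derivations that vanish in the top degree, this product equals $\theta\,(Q_0Q_1\eta)$. Hence $Q_1Q_0\eta\neq0$, and Lemma \ref{lem:AH} applies in codimension $n-1-c$. These values cover the range from $(n+1)/2$ to $n-3$, which proves (1).

For (2), the case $p=2$ follows from (1), so let $p$ be odd. Let $G=(\Z/p)^3$, let $x_1,x_2,x_3$ be a basis of $H^1(G;\F_p)$, and put $y_i=Q_0x_i$. The ring $H^*(G;\F_p)$ is exterior on the $x_i$ and polynomial on the $y_i$. For $\theta=x_1x_2x_3\,y_1^{c-2}$ we get
\[
Q_1Q_0\theta=\pm\,y_1^{c-2}\sum_{\sigma\in S_3}\sgn(\sigma)\,x_{\sigma(1)}\,y_{\sigma(2)}\,y_{\sigma(3)}^p\neq0.
\]
Now apply Theorem \ref{thm:GS} with $k=2c+2p-1$, and then Lemma \ref{lem:AH} to the pullback of $\theta$.
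\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coniveau}]
Torsion classes have coniveau at least $1$ by \cite[Th\'eor\`eme 3.1]{CTV}. On the other hand, if $\alpha\in H^3(X;\Z)$ has strong coniveau at least $1$, then its mod $2$ reduction satisfies $\bar\alpha^2=\Sq^3\bar\alpha=0$ by \cite[Proposition 3.5]{BO2}.

Apply Theorem \ref{thm:transfer} to $F_2\times F_{n-2}$, and let $y,x$ be the pullbacks of the last generators of the two factors. The torsion class $\alpha=\beta(yx)$ satisfies $\bar\alpha^2=(y^2x+yx^2)^2=y^2x^4$. This is non-zero for $n\geq6$.
\end{proof}

\section{Theta series}\label{sec:theta}

In this last section we prove Theorem \ref{thm:extension}. We keep the notation of Section \ref{subsec:lattices}, and we fix a coset $\cL=u+m\cO_K^{n+1}$.

\subsection{Gradients of theta functions}
Let $\fH_r$ be the Siegel upper half space of genus $r$, and let $\fH=\fH_1$. A real symplectic matrix $M=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ acts on $\fH_r$ by $M\Omega=(A\Omega+B)J^{-1}$, where $J=C\Omega+D$. Equivalently, $M$ carries the graph of $\Omega$ to the graph of $M\Omega$ by
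\begin{equation}\label{eq:graph}
M\begin{pmatrix}\Omega w\\ w\end{pmatrix}=\begin{pmatrix}(M\Omega)Jw\\ Jw\end{pmatrix}.
\end{equation}

We need the transformation law of the Riemann theta function with a rational characteristic; see \cite[Chapter V, \S1]{Igusa} or \cite[Chapter II, \S5]{Mumford}. Differentiating it at the origin of the elliptic variable gives the following statement.

\begin{theorem}\label{thm:riemann}
For $\alpha\in\Q^r$, let $\vartheta_\alpha(Z)=\sum_{y\in\alpha+\Z^r}y\,\exp(\pi i\,y^\T Zy)\in\C^r$. This series converges normally on $\fH_r$. For every $M$ in a suitable congruence subgroup of $\Sp_{2r}(\Z)$, there is a root of unity $\kappa$ such that
\[
\vartheta_\alpha(MZ)=\kappa\,(\det J)^{1/2}J\,\vartheta_\alpha(Z)\qquad\text{for all }Z\in\fH_r .
\]
Here $J=CZ+D$, and $\kappa$ depends on $M$ and on the holomorphic branch of the square root.
\end{theorem}

The group $\Sp_{2n+2}(K)$ acts on $\fH_{n+1}^d$ through the $d$ real embeddings of $K$. We write $J_1,\dots,J_d$ for the corresponding factors of automorphy. For $\mathbf\Omega=(\Omega_1,\dots,\Omega_d)$, set
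\[
\vartheta(\mathbf\Omega)=\sum_{x\in\cL}x^{(1)}\exp\Big(\pi i\sum_{k=1}^d (x^{(k)})^\T\Omega_k\,x^{(k)}\Big)\in\C^{n+1}.
\]

\begin{corollary}\label{cor:hilbert}
For every $M$ in a suitable congruence subgroup of $\Sp_{2n+2}(\cO_K)$, there is a root of unity $\kappa$ such that
\[
\vartheta(M\mathbf\Omega)=\kappa\,\Big(\prod_{k=1}^d\det J_k\Big)^{1/2}J_1\,\vartheta(\mathbf\Omega).
\]
\end{corollary}

\begin{proof}
Let $r=d(n+1)$. Let $W$ be the real $r\times r$ matrix whose columns are the images, under all embeddings, of a $\Z$-basis of $m\cO_K^{n+1}$. The columns of $(W^\T)^{-1}$ come from the dual basis for the trace form. So conjugation by $\diag(W^\T,W^{-1})$ embeds $\Sp_{2n+2}(K)$ in $\Sp_{2r}(\Q)$, and it takes a sufficiently deep congruence subgroup into that of Theorem \ref{thm:riemann}.

This embedding is compatible with $\mathbf\Omega\mapsto Z=W^\T\diag(\Omega_k)W$, and the factor of automorphy becomes $W^{-1}\diag(J_k)W$. Finally, $\vartheta(\mathbf\Omega)$ is the first block of $W\vartheta_\alpha(Z)$, where $\alpha$ is the coordinate vector of $u$.
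\end{proof}

\subsection{The ball inside Siegel space}
Each point of $\B^n$ is spanned by a unique vector $(1,z_1,\dots,z_n)$ with $\sum|z_i|^2<a$. The value of $-q$ on this vector has positive real part. Dividing by its principal square root, we obtain a vector $z$ with $q(z)=-1$ that depends holomorphically on the point. From now on we identify the point with this vector $z$. On $\Hy^n$ this agrees with our earlier convention.

An element $g$ of the real Lie group $\SU(h)$ then acts by
\[
g\cdot z=\mu^{-1}gz,
\]
where $\mu=\mu(g,z)$ is holomorphic in $z$ and $\mu^2=-q(gz)$. We will repeatedly use the identity
\begin{equation}\label{eq:unitary}
(gx,\bar gy)=(x,y)\qquad\text{for all }x,y\in\C^{n+1}.
\end{equation}
Below, $z^\perp$ is the orthogonal complement of $z$ for the bilinear form.

Fix $\tau\in E$ such that $\tau^{(k)}\in\fH$ for every $k$. On pairs $(y,w)\in\C^{n+1}\times\C^{n+1}$, introduce the coordinates
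\[
\xi=S^{-1}y-\tau w,\qquad \eta=S^{-1}y-\bar\tau w .
\]
A direct computation gives
\[
(\xi,\eta')-(\eta,\xi')=(\tau-\bar\tau)(y^\T w'-w^\T y').
\]
The pair $(y,w)$ is real exactly when $\eta=\bar\xi$. By \eqref{eq:unitary}, the map $(\xi,\eta)\mapsto(g\xi,\bar g\eta)$ is therefore given by a real symplectic matrix $M_g$ in the coordinates $(y,w)$.

The coordinate $\xi$ identifies $K^{2n+2}$ with $E^{n+1}$. So for $g\in\G$ we have $M_g\in\Sp_{2n+2}(K)$, and the conjugates of $M_g$ are given by the same construction at the other embeddings. Since $\G$ preserves the lattice $\cO_E^{n+1}$, the map $g\mapsto M_g$ takes a finite index subgroup of $\G$ into any given congruence subgroup.

For $z\in\B^n$, define the symmetric matrices
\[
\Omega_1(z)=\tau S+(\tau-\bar\tau)\,Szz^\T S,\qquad \Omega_k=\tau^{(k)}S^{(k)}\quad(k\geq2),
\]
and let $\mathbf\Omega(z)=(\Omega_1(z),\Omega_2,\dots,\Omega_d)$.

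\begin{lemma}\label{lem:embedding}
The map $z\mapsto\mathbf\Omega(z)$ takes values in $\fH_{n+1}^d$, and $M_g\mathbf\Omega(z)=\mathbf\Omega(g\cdot z)$ for $g\in\G$. The factors of automorphy of $M_g$ at $\mathbf\Omega(z)$ satisfy
\[
J_1z=gz,\qquad J_1w=\bar gw\ \text{ for }w\in z^\perp,\qquad \prod_{k=1}^d\det J_k=\mu^2 .
\]
\end{lemma}

\begin{proof}
The matrix $S^{-1}\Omega_1(z)$ acts by $\bar\tau$ on $z$ and by $\tau$ on $z^\perp$. So in the coordinates $(\xi,\eta)$, the graph of $\Omega_1(z)$ is $\C z\times z^\perp$. By \eqref{eq:unitary}, for any $g\in\SU(h)$ the matrix $M_g$ maps this subspace to $\C gz\times(gz)^\perp$, which is the graph of $\Omega_1(g\cdot z)$. We have $\Omega_1(o)=\diag(-a\bar\tau,\tau,\dots,\tau)\in\fH_{n+1}$, and $\SU(h)$ acts transitively on $\B^n$. Hence $\Omega_1$ is an equivariant map into $\fH_{n+1}$.

The formulas for $J_1$ follow from \eqref{eq:graph}, since $w=(\eta-\xi)/(\tau-\bar\tau)$. They show that $\bar g^{-1}J_1$ is the identity on $z^\perp$. Moreover,
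\[
(z,\bar g^{-1}J_1z)=(gz,gz)=\mu^2(z,z),
\]
so $\bar g^{-1}J_1$ acts by $\mu^2$ on $\C^{n+1}/z^\perp$. As $\det g=1$, we get $\det J_1=\mu^2$.

For $k\geq2$ the matrix $S^{(k)}$ is positive definite, so $\Omega_k\in\fH_{n+1}$. Its graph is the subspace $\xi=0$, which is preserved by $\G$. Here $J_k$ is the complex conjugate of $g^{(k)}$, and it has determinant $1$.
\end{proof}

\subsection{Invariant one-forms}
Write $\vartheta(z)=\vartheta(\mathbf\Omega(z))$, and consider the holomorphic $1$-form
\[
\omega_\tau=(\vartheta(z),dz)
\]
on $\B^n$. For $\tau=(\tau_1,\dots,\tau_d)\in\fH^d$ and $x\in\cL$, set
\[
\lambda=\operatorname{Im}\tau_1,\qquad \mathbf e_\tau(x)=\exp\Big(\pi i\sum_{k=1}^d\tau_k\,q(x)^{(k)}\Big).
\]
We regard our element $\tau\in E$ as the point $(\tau^{(k)})_k$ of $\fH^d$. Since $x^\T\Omega_1(z)x=\tau q(x)+2i\lambda(x,z)^2$, we have
\begin{equation}\label{eq:omega}
\omega_\tau=\sum_{x\in\cL}\mathbf e_\tau(x)\,e^{-2\pi\lambda(x,z)^2}\,d(x,z).
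\end{equation}
Each term is closed, so $\omega_\tau$ is closed.

\begin{proposition}\label{prop:invariant}
The form $\omega_\tau$ is invariant under a finite index subgroup $\G_\tau<\G$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:hilbert} and Lemma \ref{lem:embedding}, for each $g$ in a finite index subgroup of $\G$ there is a root of unity $\kappa(g)$ such that
\[
\vartheta(z')=\kappa(g)\,\mu\,J_1\vartheta(z),\qquad\text{where }z'=g\cdot z .
\]
Decompose $\vartheta(z)=\vartheta^\perp+cz$ with $\vartheta^\perp\in z^\perp$. Then $J_1\vartheta(z)=\bar g\vartheta^\perp+c\mu z'$. Differentiating $q(z)=q(z')=-1$ gives $(z,dz)=(z',dz')=0$. We also have $dz'=\mu^{-1}g\,dz+d(\mu^{-1})\,gz$. Using \eqref{eq:unitary}, we find
\[
g^*\omega_\tau=\kappa(g)\,\mu\,(\bar g\vartheta^\perp,dz')
=\kappa(g)\big((\vartheta^\perp,dz)+\mu\,d(\mu^{-1})\,(\vartheta^\perp,z)\big)
=\kappa(g)\,\omega_\tau .
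\]
If $\omega_\tau=0$, there is nothing to prove. Otherwise $\kappa$ is a character of a finitely generated group with values in the roots of unity. Its image is then finite, and we let $\G_\tau$ be its kernel.
\end{proof}

\subsection{Periods along the real locus}
On $\Hy^n$, the series \eqref{eq:omega} makes sense for every $\tau\in\fH^d$. It converges absolutely, and locally uniformly in $(\tau,z)$, because
\begin{equation}\label{eq:majorant}
|\mathbf e_\tau(x)|\,e^{-2\pi\lambda(x,z)^2}
=\exp\Big(-\pi\lambda\big(q(x)+2(x,z)^2\big)-\pi\sum_{k\geq2}\operatorname{Im}(\tau_k)\,q(x)^{(k)}\Big)
\end{equation}
is a Gaussian on $K^{n+1}\otimes\R$.

\begin{lemma}\label{lem:periods}
For $\tau\in\fH^d$ and $\gamma\in\GR$, we have
\begin{equation}\label{eq:periods}
\sqrt{2\lambda}\int_o^{\gamma o}\omega_\tau=\frac12\sum_{x\in\cL}\mathbf e_\tau(x)\big(\sgn(x,\gamma o)-\sgn(x,o)\big).
\end{equation}
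The series converges absolutely, and locally uniformly in $\tau$.
\end{lemma}

\begin{proof}
Let $\Phi(s)=\sqrt2\int_0^se^{-2\pi y^2}\,dy$. Integrating \eqref{eq:omega} term by term along the geodesic $[o,\gamma o]$, the left side of \eqref{eq:periods} becomes
\[
\sum_{x\in\cL}\mathbf e_\tau(x)\Big(\Phi\big(\sqrt\lambda\,(x,\gamma o)\big)-\Phi\big(\sqrt\lambda\,(x,o)\big)\Big).
\]
We have $|\Phi(s)-\frac12\sgn s|\leq\frac12e^{-2\pi s^2}$. So by \eqref{eq:majorant}, the series
\[
R(z)=\sum_{x\in\cL}\mathbf e_\tau(x)\Big(\Phi\big(\sqrt\lambda\,(x,z)\big)-\tfrac12\sgn(x,z)\Big)
\]
converges absolutely, and locally uniformly in $\tau$, for each $z\in\Hy^n$. The two sides of \eqref{eq:periods} differ, term by term, by $R(\gamma o)-R(o)$. This proves the convergence statement. Since $\gamma$ preserves $\cL$ and $q$, we have $R(\gamma o)=R(o)$, and the identity follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extension}}
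Let $t=t_{u,s}$ be a wall homomorphism and let $\cL=u+m\cO_K^{n+1}$. Let $U\subset\Hom(\GR,\C)$ be the set of homomorphisms that agree on $\G'\cap\GR$ with some homomorphism $\G'\to\C$, for some finite index subgroup $\G'<\G$. This is a linear subspace of a finite-dimensional vector space, so it is closed.

Denote the right side of \eqref{eq:periods} by $\Theta_\tau(\gamma)$. Reindexing shows that $\Theta_\tau\in\Hom(\GR,\C)$, and Lemma \ref{lem:periods} shows that it depends continuously on $\tau\in\fH^d$.

Suppose that $\tau$ comes from $E$. The form $\omega_\tau$ is closed on the simply connected space $\B^n$, and it is $\G_\tau$-invariant by Proposition \ref{prop:invariant}. Hence
\[
g\longmapsto\sqrt{2\lambda}\int_o^{g\cdot o}\omega_\tau
\]
is a homomorphism $\G_\tau\to\C$. By Lemma \ref{lem:periods}, it agrees with $\Theta_\tau$ on $\G_\tau\cap\GR$. Thus $\Theta_\tau\in U$. The field $E$ is dense in $E\otimes\R=\C^d$ and $U$ is closed, so $\Theta_\tau\in U$ for every $\tau\in\fH^d$.

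Grouping the terms of \eqref{eq:periods} by the value of $q$ gives a Fourier expansion
\[
\Theta_\tau=\sum_{\nu\in\cO_K}c_\nu\exp\Big(\pi i\sum_{k=1}^d\tau_k\,\nu^{(k)}\Big),
\]
in which $c_s=t_{u,s}$ by Definition \ref{def:wall}. As functions of $\operatorname{Re}\tau$, the exponentials are distinct characters of the torus $\R^d/2\mathfrak d^{-1}$, where $\mathfrak d$ is the different of $K$. So $c_s$ is an integral of scalar multiples of the $\Theta_\tau$ over this torus, and it lies in $U$.

We have found a finite index subgroup $\G'<\G$ and a homomorphism $\G'\to\C$ that agrees with $t$ on $\G'\cap\GR$. Composing it with a $\Q$-linear retraction $\C\to\Q$ completes the proof. \qed

\end{document}
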